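# Interior regularity of area minimizing currents within a $C^{1,1}$-submanifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interior singular set of an area minimizing integral $m$-current has Hausdorff dimension at most $m-2$ if the ambient space is a $C^{1,1}$-submanifold of a Euclidean space, or carries a $C^{1,1}$ Riemannian metric. It is enough that the first derivatives of the metric have modulus of continuity $s\log^{3/2}(1/s)$, and the exponent $3/2$ cannot be increased. In both settings, the singular set can have positive $m$-dimensional measure when the ambient space is only $C^{1,\alpha}$ for every $\alpha<1$.

## 1. Introduction

Let $m\ge2$ and $n\ge1$. For $a\ge0$ put $\varpi_a(s)=s\log^a(e+1/s)$. A $C^1$ map is *of class $\mathcal C_a$* if its derivative locally has modulus of continuity $C\varpi_a$. Thus $\mathcal C_0=C^{1,1}$, and $\mathcal C_a\subset C^{1,\alpha}$ for all $a$ and all $\alpha<1$.

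**Definition.** A locally integral $m$-current $T$ in a Riemannian manifold $(U,g)$ is *area minimizing* if $\|T\|_g(V)\le\|T+\partial S\|_g(V)$ for every open $V\Subset U$ and every integral $(m+1)$-current $S$ compactly supported in $V$.

**Definition.** A point of $\operatorname{spt}T\setminus\operatorname{spt}\partial T$ is *regular* if $\operatorname{spt}T$ is an $m$-dimensional $C^1$-submanifold near it. The remaining points of this set form $\operatorname{Sing}_{\rm i}(T)$.

Our main result is the following.

**Theorem 1.1.** *Let $g$ be a Riemannian metric of class $\mathcal C_{3/2}$ on an open set $U\subset\mathbb R^{m+n}$, and let $T$ be an area minimizing $m$-current in $(U,g)$. Then*
$$\dim_{\mathcal H}\operatorname{Sing}_{\rm i}(T)\le m-2 .$$

The metric induced on a $C^{1,1}$-submanifold is only Lipschitz in graphical coordinates, but it is of class $\mathcal C_1$ in harmonic coordinates. This gives the extrinsic statement.

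**Theorem 1.2.** *If $T$ is an area minimizing $m$-current in an embedded $(m+n)$-dimensional $C^{1,1}$-submanifold $\Sigma$ of a Euclidean space, then $\dim_{\mathcal H}\operatorname{Sing}_{\rm i}(T)\le m-2$.*

Both results are optimal.

**Theorem 1.3.** *There is an area minimizing $m$-current $T$ without boundary such that $\mathcal H^m(\operatorname{Sing}_{\rm i}(T))>0$ in each of the following settings:*

1. *a metric of class $\mathcal C_a$ on an open subset of $\mathbb R^{m+n}$, for any $a>3/2$ and $n\ge4$;*
2. *a metric of class $\mathcal C_a$ on an open subset of $\mathbb R^{m+n}$, or a hypersurface of class $\mathcal C_a$ in $\mathbb R^{m+n+1}$, for any $a>2$ and $n\ge1$.*

Hence $C^{1,1}$ is the exact threshold in the Hölder scale, for metrics and for submanifolds, in every codimension. For metrics and $n\ge4$, the exact threshold in the logarithmic scale is $a=3/2$. We do not determine the logarithmic threshold for $n\le3$ or for submanifolds.

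The bound $m-2$ is due to Almgren [Alm] for $\Sigma\in C^5$ and to De Lellis and Spadaro [DS1–DS5] for $\Sigma\in C^{3,\alpha}$. The weakest hypothesis known to us is that of Nardulli and Resende [NR], who treat $C^{2,\alpha}$-submanifolds and, through an isometric embedding, $C^{2,\alpha}$ metrics. They expect the result for $C^2$ metrics, and Theorem 1.1 confirms this. In smoother ambient spaces the singular set is known to be rectifiable [DMS, KW]; we do not address that question.

### General framework

We measure $T$ at each point and scale by its distance from the best minimal graph. If this distance does not vanish to infinite order at a point, then it is doubling at most scales. At those scales the blow-up is a Dir-minimizer whose sheets do not all coincide. The linear theory and a covering argument show that such points have dimension at most $m-2$ (Section 5).

It remains to prove that points of infinite order are regular. For this we construct a center manifold (Section 3) and prove a Carleman estimate for $T$ relative to it (Section 4). The nonlinear errors are controlled by a superlinear excess estimate (Section 2).

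### What is new in this work

The center manifolds of [DS4, NR] are glued along a Whitney decomposition, and the frequency estimate uses the derivative of their mean curvature. Ours solves a single penalized equation: its mean curvature is a large multiple of its displacement from the average of the sheets. This term has a favorable sign in the Carleman estimate, so no third derivatives are needed. From Almgren's program we import only the theory of $Q$-valued functions and their graphs, and the first Lipschitz approximation of [DS3].

Several ingredients have precedents.

- Comparison with the best minimal graph is used in [BDF], and fitted minimal graphs in [OAI], for stationary varifolds in Euclidean space.
- Brena and Decio [BD] prove unique continuation for a Euclidean minimizer having infinite order contact with one fixed minimal surface.
- Halavati and Spolaor [HS] derive Carleman estimates for Dir-stationary $Q$-valued maps from inner and outer variations. Convexified weights are classical [Hör].
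- The use of Gehring's method for the excess comes from [DS3], and our treatment of points of top density is close to the capacity argument of [DS5].
- Theorem 1.3(1) adapts Meshkov's switching between modes [Mes], and Theorem 1.3(2) refines known branching geodesics [Har; AKKLT, §2.5]. Prescribed singular sets appear in [GS] for almost minimizers and in [Liu] for smooth metrics.

## 2. Preliminaries and excess estimates

Until Section 6 we write $\varpi=\varpi_{3/2}$, an increasing function. We work locally, with $\partial T=0$. Points are written $(x,y)\in\mathbb R^m\times\mathbb R^n$, and $\mathbf p(x,y)=x$, $\pi_0=\mathbb R^m\times\{0\}$, $\mathbf C_r(x)=B_r(x)\times\mathbb R^n$. The symbols $\|T\|$, $\vec T$, $\mathbf M$ refer to the Euclidean structure of the coordinates in use.

*Normalized coordinates at $p$* are affine coordinates centered at $p$ in which $g(p)=\delta$. Their balls are denoted by $\mathbf B_r(p)$, and $\Theta(p,r)=\|T\|_g(\mathbf B_r(p))/(\omega_mr^m)$.

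### 2.1. Known results

**(F1)** In a $C^1$ metric, $T$ is stationary and $e^{Cr}\Theta(p,r)$ is nondecreasing. Its limit $\Theta(p)$ is at least $1$ on $\operatorname{spt}T$, and locally $\|T\|(\mathbf B_r)\le C_0r^m$. If $f\ge0$ is $C^2$ and $\operatorname{tr}_\pi\nabla^2f\ge-M$ for all $m$-planes $\pi$ at points of $\operatorname{spt}T$, where $M\ge0$, then for $p\in\operatorname{spt}T$
$$f(p)\le Cr^{-m}\int_{\mathbf B_r(p)}f\,d\|T\|+CMr^2 .$$
The proofs are those of [Sim, §§17–18], using $\nabla^2|q|^2=2g+O(|q|)$. Adding $M|q|^2$ to $f$ reduces the last assertion to $M=0$.

**(F2)** Minimizers of bounded mass, for metrics converging to $\delta$ in $C^1$, subconverge to a Euclidean minimizer. Mass measures and supports converge locally, and the density is upper semicontinuous. On a minimizing cone that is not a multiple of a plane, the points of maximal density form a subspace of dimension at most $m-2$ [Sim, §§34–35].

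**(F3)** There is a bi-Lipschitz embedding $\boldsymbol\xi$ of $\mathcal A_Q(\mathbb R^n)$ in a Euclidean space, with $|D(\boldsymbol\xi\circ u)|=|Du|$, and a Lipschitz retraction $\boldsymbol\rho$ onto its image. Sobolev $Q$-valued maps can be approximated strongly by Lipschitz ones. A Dir-minimizer $u$ on a ball is continuous. Either $u=Q[\![\zeta]\!]$ with $\zeta$ harmonic, or the set where its $Q$ values coincide has dimension at most $m-2$ [DS1, Chapter 2, Theorem 0.9, Proposition 3.22].

For a current with bounded support, no boundary in $\mathbf C_r$, and $\mathbf p_\sharp T=Q[\![B_r]\!]$ there, set
$$t=|\vec T-\vec\pi_0|,\qquad \mathbf e(B)=\|T\|(\mathbf p^{-1}B)-Q|B|=\tfrac12\int_{\mathbf p^{-1}B}t^2\,d\|T\| .$$

**(F4)** If $r=4$ and $\mathbf e(B_4)\le E$ with $E$ small, there are $u:B_3\to\mathcal A_Q(\mathbb R^n)$ and $\mathcal K\subset B_3$ such that $T=\mathbf G_u$ over $\mathcal K$ and
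$$\operatorname{Lip}u\le CE^{\frac1{4m}},\qquad |B_3\setminus\mathcal K|+\|T-\mathbf G_u\|(\mathbf C_3)\le CE^{1-\frac1{2m}},\qquad\int_{B_3}|Du|^2\le CE .$$
This is [DS3, Proposition 3.2 of the arXiv version] with threshold $E^{1/2m}$; no minimality is assumed. The excess of a graph $\mathbf G_v$ is $\frac12(1+O(\operatorname{Lip}(v)^2))\int|Dv|^2$ [DS2].

### 2.2. Minimal graphs

After dilating normalized coordinates by $1/r$, on any fixed bounded set we have
$$\|g-\delta\|_{C^1}\le\theta_g,\qquad |Dg(q)-Dg(q')|\le\theta_g\varpi(|q-q'|),\qquad\theta_g=Cr .$$
We fix a small dimensional constant $\theta_0$, and $\theta$ denotes a number in $[\theta_g,\theta_0]$.

If $\vec H$ is the mean curvature vector of the graph of $h$, put
$$\mathcal M(h)=(dy-dh)(\vec H)=\gamma^{ij}(x,h,Dh)\,\partial_{ij}h+b(x,h,Dh).$$
Here $\gamma^{ij}$ is the inverse of the induced metric. The term $b$ is linear in $Dg$ and smooth in $g$ and $Dh$. Write $\gamma_v,b_v$ for the coefficients evaluated at $h+v$. If $\|h\|_{C^2}\le\theta$ and $\|v\|_{C^1}\le C\theta$, then
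$$\mathcal M(h+v)=\gamma_v^{ij}\partial_{ij}v+\mathcal M(h)+\mathcal R(v),\qquad|\mathcal R(v)|\le C\theta|Dv|+C\theta_g\varpi(|v|),\tag{2.1}$$
where $\mathcal R(v)=(\gamma_v-\gamma_0)^{ij}\partial_{ij}h+b_v-b_0$.

The principal part is scalar and close to the Laplacian. So the maximum principle, the $W^{2,4m}$ and $C^{1,3/4}$ estimates, and the Schauder estimates [GT] apply componentwise.

**Lemma 2.1.** *Let $\|h\|_{C^2(B_2)}\le\theta_0$ and $|\mathcal M(h)|\le s\le\theta_0$, and assume $\theta_g\log^{3/2}(e+1/s)\le\theta_0$. Then some $h'\in C^2(B_2)$ satisfies $\mathcal M(h')=0$ and $\|h'-h\|_{C^1}\le Cs$.*

*Proof.* Given $v$ with $\|v\|_{C^1}\le Ls$, solve $\gamma_v^{ij}\partial_{ij}v'=-\mathcal M(h)-\mathcal R(v)$ with zero boundary values. Then $\|v'\|_{C^{1,3/4}}\le C(1+\theta_0L)s\le Ls$ for a suitable dimensional $L$. Apply Schauder's fixed point theorem and interior regularity. ∎

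**Definition 2.2.** For $p\in\operatorname{spt}T$, let $\mathbf d(p,r)$ be the smaller of $r$ and
$$\inf\ \sup\{|y-h(x)|:(x,y)\in\operatorname{spt}T\cap\mathbf B_r(p)\}.$$
The infimum runs over all normalized coordinates at $p$ and all $h\in C^2(B_r)$ with $\mathcal M(h)=0$ and $|Dh|\le\theta_0$. This quantity is nondecreasing in $r$. We say that $p$ has *infinite order* if $\mathbf d(p,r)=O(r^k)$ for every $k$.

**Lemma 2.3.** *Let $p_k$ stay in a compact set and $r_k\to0$. Suppose that the dilations $T_k$ of $T$ by $1/r_k$, in normalized coordinates at $p_k$, converge in $\mathbf B_2$ to $Q[\![\pi_0]\!]$ with $Q\ge1$. Then $\mathbf d(p_k,r_k)/r_k\to0$.*

*If $\mathbf d(p_k,r_k)/r_k<W_k\to0$, then for large $k$ there are minimal graphs $h_k$ over $B_{1/2}$, bounded in $C^{2,3/4}$ and tending to $0$ in $C^{2,1/2}$, with $|y-h_k|\le2W_k$ on $\operatorname{spt}T_k\cap(B_{1/2}\times B_{1/2})$.*

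*Proof.* The first claim follows from convergence of supports and Lemma 2.1 with $h=0$. For the second, take competitors in Definition 2.2 at distance less than $W_k$. They are bounded in $C^{2,3/4}(B_{3/4})$, and every limit graph is a piece of $\pi_0$. Rewrite them as graphs over $\pi_0$. ∎

### 2.3. Flattening and the excess

Given $h$ with $\|h\|_{C^2}\le\theta$, we use coordinates $(x,z)$ with $z=y-h(x)$. The metric becomes $G$, with $\|G-\delta\|_{C^1}\le C\theta$.

For the leaves $\{z=\text{const}\}$, let $\gamma^{ij}$ be the inverse induced metric and $J$ the volume density. Let $N$ be the metric of their normal bundle, identified with $\mathbb R^n$ by $dz$. Their mean curvature is $\mathcal H(x,z)=\mathcal M(h+z)(x)$. For every $m$-plane $\pi$,
$$|\mathcal H-\mathcal M(h)|\le C\theta_g\varpi(|z|),\qquad|\operatorname{tr}_\pi\nabla^2z+\mathcal H|\le C\theta|\nabla^\pi z| .\tag{2.2}$$
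The second bound holds because its left side vanishes for $\pi=\pi_0$ and $|\nabla^2z|\le C\theta$.

Let $\omega$ be the $m$-form $G$-dual to the unit tangent $m$-vector of the leaves, and put $e(\eta)=|\eta|_G-\omega(\eta)$. Then $|d\omega|\le C\theta$. The first variation formula for the leaves gives
$$d\omega(v,\partial_1,\dots,\partial_m)=-J\,N(\mathcal H,v)\qquad\text{for }v\in\{0\}\times\mathbb R^n.\tag{2.3}$$

**Assumption 2.4.** In flattened coordinates, $T$ is area minimizing without boundary in $B_8\times B_1$ and supported in $\{|z|\le W\}$. It satisfies the mass bound of (F1), and $\mathbf p_\sharp T=Q[\![B_8]\!]$ with $Q\ge1$. Moreover $|\mathcal H|\le\beta W$ on $\{|z|\le W\}$.

**Proposition 2.5.** *There is $\gamma_0=\gamma_0(m,n,Q)\in(0,1)$ such that, under Assumption 2.4 and for $W$ small in terms of $m,n,Q,C_0,\beta$,*
$$\int_{\mathbf C_4}t^2\,d\|T\|\le CW^2,\qquad\int_{\mathbf C_1}t^3\,d\|T\|\le CW^{2+\gamma_0}.\tag{2.4}$$
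*For $q\in\operatorname{spt}T\cap\mathbf C_1$ and $s\le1/2$,*
$$|z(q)|^2\le Cs^{-m}\int_{\mathbf C_s(\mathbf pq)}|z|^2\,d\|T\|+C(\beta+\theta)s^2W^2 .\tag{2.5}$$
*The constants in (2.4) may depend on $\beta$. Those in (2.5) do not, and (2.5) uses only the data over $B_2$.*

*Proof.* By (2.2), $\operatorname{tr}_\pi\nabla^2|z|^2\ge-C(\beta+\theta)W^2$. So (2.5) follows from (F1).

*Step 1: almost minimality.* Let $B_r(x)\Subset B_8$ be such that $T\llcorner\mathbf C_r(x)$ is integral. Let $T'$ be an integral current with the same boundary and with compact support in $\overline{\mathbf C_r(x)}$. We claim that
$$\mathbf e(B_r(x))\le(1+C\theta+CW)\big(\mathbf M(T')-Q\omega_mr^m\big)+C(\beta+\theta)W^2r^m.\tag{2.6}$$
Projecting onto $\{|z|\le W\}$, we may assume that $T'$ is supported there.

For a Euclidean unit $m$-vector $\eta$, the quantity $2e(\eta)/|\eta|_G$ is the squared $G$-distance between the $G$-normalizations of $\eta$ and $\vec\pi_0$. Hence $e(\eta)=\frac12(1+O(\theta))|\eta-\vec\pi_0|^2$.

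The cycle $Z=T\llcorner\mathbf C_r(x)-T'$ has $\mathbf p_\sharp Z=0$. The homotopy $(x,sz)$ therefore gives $Z(\omega)=Z(\omega')$ for a form $\omega'$ which, by (2.3), satisfies
$$|\omega'(\eta)|\le CW(\beta W+\theta|\eta-\vec\pi_0|)\le C(\beta+\theta)W^2+\theta|\eta-\vec\pi_0|^2 .$$
Minimality gives $\int_{\mathbf C_r(x)}e(\vec T)\,d\|T\|\le\int e(\vec T')\,d\|T'\|+|Z(\omega)|$, and (2.6) follows.

*Step 2: the quadratic bound.* For $4\le r<r'\le7$, push $T\llcorner\mathbf C_{r'}$ forward by $(x,\chi(x)z)$, where $\chi=0$ on $B_r$ and $\chi=1$ near $\partial B_{r'}$. Over $B_r$ the image is $Q[\![B_r]\!]$.

On the annulus, the horizontal component of $\vec T$ is unchanged and the other components become $O(t+W|D\chi|)$. The excess of the image is thus at most $C\int(t^2+W^2|D\chi|^2)\,d\|T\|$, integrated over the annulus. By (2.6),
$$\mathbf e(B_r)\le C\,\mathbf e(B_{r'}\setminus B_r)+CW^2(r'-r)^{-2}.$$
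Hole filling and the usual iteration give the first bound in (2.4).

*Step 3: graphical competitors.* Let $E,u$ be as in (F4). Suppose $\operatorname{Lip}v\le1$ and $v=u$ on $B_{r'}\setminus B_r$, where $r<r'\le3$. Some slice of $T-\mathbf G_u$ at a radius in $(r,r')$ has mass at most $CE^{1-1/2m}/(r'-r)$. Fill it inside the closed cylinder by the isoperimetric inequality, and add $\mathbf G_v$. Then (2.6) gives
$$\mathbf e(B_r)\le\tfrac12\big(1+C\theta+CW+C\operatorname{Lip}(v)^2\big)\int_{B_{r'}}|Dv|^2+C_{r'-r}E^{1+\frac1{2m-2}}+C(\beta+\theta)W^2 .\tag{2.7}$$
Inequality (2.6) is invariant under dilations when the number $W$ is kept fixed. So (2.7) holds after rescaling any smaller ball.

*Step 4: a reverse inequality.* There is $c=c(m,n,Q)>0$ with the following property. Let $B_{4s}(x)\subset B_4$ and $E=s^{-m}\mathbf e(B_{4s}(x))$. If
$$E\le c,\qquad(\beta+\theta)W^2\le cE,\qquad s^{-m}\int_{\mathbf C_{4s}(x)}t\,d\|T\|\le c\sqrt E,$$
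then $\mathbf e(B_s(x))\le4^{-m}\mathbf e(B_{4s}(x))$.

To see this, rescale to $s=1$ and put $U=\boldsymbol\xi\circ u$, with mean $\bar U$. By (F4), $\|DU\|_{L^1}\le C(c+E^{1/4})\sqrt E$. The Sobolev–Poincaré inequality and interpolation give
$$\|U-\bar U\|_{L^2}^2\le C\|DU\|_{L^1}^{4/m}\|DU\|_{L^2}^{2-4/m}\le Cc^{1/m}E .$$
For an integer $j$, choose an annulus of width $1/j$ in $B_2\setminus B_1$ on which $\int|DU|^2\le CE/j$. Let $\chi$ pass from $0$ to $1$ across its inner half. Apply (2.7) to $v=\boldsymbol\xi^{-1}\boldsymbol\rho(\bar U+\chi(U-\bar U))$ to get
$$\mathbf e(B_1)\le\big(C/j+Cj^2c^{1/m}+C_jc^{\frac1{2m-2}}+Cc\big)E.$$
Choose first $j$ and then $c$.

*Step 5: iteration on level sets.* Put $F(\lambda,r)=\int_{\mathbf C_r\cap\{t^2>\lambda\}}t^2\,d\|T\|$. Fix $\lambda\in[W,W^{1/2}]$ and $r\le2$. Let $\Omega$ be the set of $x\in B_r$ for which $\mathbf e(B_s(x))>\lambda s^m$ for some $s\le1$. For each such $x$, choose such a radius $s_x$ larger than half their supremum. Step 2 gives $s_x\le CW^{1/m}$.

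The conclusion of Step 4 fails at $(x,s_x)$, so $\int_{\mathbf C_{4s_x}(x)}t\,d\|T\|\ge c\sqrt\lambda\,s_x^m$. This cylinder has mass at most $Cs_x^m$ and excess at most $C\lambda s_x^m$. Hence the regions $t^2\le\lambda/L$ and $t^2>L\lambda$ contribute at most $C\sqrt{\lambda/L}\,s_x^m$ to the integral. For $L=L(m,n,Q)$ large,
$$\mathbf e(B_{20s_x}(x))\le C\lambda s_x^m\le C\int_{\mathbf C_{4s_x}(x)\cap\{\lambda/L<t^2\le L\lambda\}}t^2\,d\|T\| .$$

On $B_r\setminus\Omega$ we have $\mathbf e\le C\lambda\,\mathcal L^m$. If $A$ is a piece of the carrying rectifiable set lying over $B_r\setminus\Omega$, on which $t^2>L\lambda$, then
$$\tfrac12L\lambda\|T\|(A)\le\mathbf e(\mathbf pA)\le C\lambda|\mathbf pA|\le C\lambda\|T\|(A).$$
Thus $\|T\|(A)=0$ if $L$ is large. Vitali's lemma now gives
$$F(L\lambda,r)\le C_1\big(F(\lambda/L,r')-F(L\lambda,r)\big),\qquad r'=r+CW^{1/m}.$$
So $F(L\lambda,r)\le\frac{C_1}{1+C_1}F(\lambda/L,r')$.

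We iterate this about $\log(1/W)/(4\log L)$ times. The total loss of radius is less than $1$, and we obtain $F(LW^{1/2},1)\le CW^{2+\gamma_0}$ for some $\gamma_0\le1/4$. Since $t\le2$, and $t\le CW^{1/4}$ on the remaining set, (2.4) follows. ∎

## 3. Existence of the penalized center manifold

This section and the next prove the following.

**Theorem 3.1.** *Near a point of infinite order, $T$ is an integer multiple of a $C^{2,1/2}$ minimal graph.*

### 3.1. Reduction to an improvement statement

**Lemma 3.2.** *Let $p$ have infinite order. After choosing normalized coordinates, dilating, and restricting $T$ to $B_1\times B_1$, we have $\mathbf p_\sharp T=Q[\![B_1]\!]$ with $Q\ge1$. Moreover there is $h_0\in C^{2,1/2}(B_1)$, with $h_0(0)=0$ and $Dh_0(0)=0$, such that for every $k$*
$$\sup_{\operatorname{spt}T\cap\mathbf C_r}|y-h_0|+\|\mathcal M(h_0)\|_{C^{0,1/2}(B_r)}=O(r^k).$$

*Proof.* Every tangent cone at $p$ is supported in a limit of the comparison graphs. It is therefore a plane, with multiplicity $Q=\Theta(p)$.

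Let $r_j=2^{-j}$. For large $j$, Lemma 2.3 gives a minimal graph $M_j$ over a disk of radius $r_j/2$. It has small scale-invariant $C^{2,1/2}$ norm and bounded scale-invariant $C^{2,3/4}$ norm, and the nearby support is within $O(r_j^k)$ of it for all $k$. The current projects onto the disk with multiplicity $Q$, so every fiber meets the support.

Consequently $M_j$ and $M_{j+1}$ differ by $O(r_j^k)$ over $B_{r_j/8}$ in $C^0$, and hence in $C^{2,1/2}$ by interpolation. Their central tangent planes converge, and we take the limit as $\pi_0$. Glue the graphs by a partition of unity on the annuli $r_j/80<|x|<r_j/20$.

The result $h_0$ is $C^{2,1/2}$ because the differences are summable. On these annuli, $\mathcal M(h_0)$ is $O(r_j^k)$ in $C^0$ and polynomially bounded in $C^{0,3/4}$. Interpolation finishes the proof. ∎

We keep this setting, with $\theta=\theta_0$. Fix an integer $K\ge m+20$ with $(K-1)\gamma_0\ge m+3$. For a large integer $\tau$ and $R\in[1/4,1/2]$, put
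$$r=|x|,\qquad\ell=r/\tau,\qquad R_i=R-i\tau^{-1/2}.$$
Constants $C$ may depend on $m,n,Q,C_0$ but not on $\tau$.

Call $h_*\in C^{2,1/2}(B_R)$ *$(\tau,R)$-admissible* if, for $0<|x|<R$,
$$|y-h_*(x)|\le\ell^K\ \text{ whenever }(x,y)\in\operatorname{spt}T,\qquad\|\mathcal M(h_*)\|_{C^{0,1/2}(B_\ell(x)\cap B_R)}\le\ell^K .$$

**Proposition 3.3.** *If $\tau\ge\tau_0(m,n,Q,C_0)$ and $h_*$ is $(\tau,R)$-admissible with $\|h_*\|_{C^{2,1/2}}\le\theta/2$, then there is a $(2\tau,R_7)$-admissible $h$ with $\|h-h_*\|_{C^{2,1/2}(B_{R_7})}\le1/\tau$.*

*Proof of Theorem 3.1.* Enlarge $\tau_0$ so that $\tau_j=2^j\tau_0$ satisfies $\sum7\tau_j^{-1/2}\le1/4$ and $\sum1/\tau_j\le\theta/4$. After a further dilation, $h_0$ is $(\tau_0,1/2)$-admissible and has norm at most $\theta/4$.

Iterating Proposition 3.3 gives a sequence that converges in $C^{2,1/2}(B_{1/4})$. The limit graph is minimal and contains the support. The constancy theorem concludes the proof. ∎

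### 3.2. Construction of the center manifold

Let $\bar y(x)=Q^{-1}\langle T,\mathbf p,x\rangle(y)$ be the average of the slices. Fix a standard mollifier $\varphi$ and put
$$\sigma=\ell^{m+4},\qquad Sf(x)=\int f(x+\sigma(x)\zeta)\varphi(\zeta)\,d\zeta,\qquad\kappa=\kappa_0\ell^{-2}.$$
The dimensional constant $\kappa_0$ is chosen so that, for matrices $\gamma$ near the identity,
$$\gamma^{ij}\partial_{ij}r^k-\kappa r^k\le-\ell^{-2}r^k\qquad(1\le k\le2\tau).\tag{3.1}$$

Suppose $\operatorname{Lip}h\le1$ and $|y-h|\le W\le\sigma(x)$ on the support over $B_{\sigma(x)}(x)$. That part of $T$ has mass at most $C\sigma^m$, so at $x$
$$|S(\bar y-h)|+\sigma|DS(\bar y-h)|\le CW.\tag{3.2}$$

**Theorem 3.4 (Center manifold).** *Under the hypotheses of Proposition 3.3, there is $h\in C^1(B_R)$ with the following properties in $B_{R_2}$:*

- **(A)** *$\mathcal M(h)=-\kappa\Phi$ for $x\ne0$, where $\Phi=S(\bar y-h)$;*
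- **(B)** *$\|h-h_*\|_{C^{2,1/2}}\le1/\tau$, and $|y-h|\le C\ell^K$ on $\operatorname{spt}T$;*
- **(C)** *$|y-h|\le C'r^{2\tau}$ on $\operatorname{spt}T$, where $C'$ may depend on $\tau$ and $T$.*

*In particular $h(0)=0$ and $Dh(0)=0$.*

*Proof.* By (2.1), for $h=h_*+v$ equation (A) reads
$$\gamma_v^{ij}\partial_{ij}v-\kappa v=f_v:=\kappa(Sv-v)-\kappa S(\bar y-h_*)-\mathcal M(h_*)-\mathcal R(v).\tag{3.3}$$
Let $\chi$ equal $1$ on $B_{R_1}$ and be supported in $B_{R_{1/2}}$. Define
$$\mathcal V=\{v\in C^1(\mathbb R^m\setminus\{0\}):|v|+\ell|Dv|\le L\ell^K\}.$$
For $v\in\mathcal V$, (2.1) and (3.2) give $|\chi f_v|\le C(1+L/\tau)\ell^{K-2}$. Consider the linear problem
$$\big(\chi\gamma_v^{ij}+(1-\chi)\delta^{ij}\big)\partial_{ij}v'-\kappa v'=\chi f_v\qquad\text{in }\mathbb R^m\setminus\{0\}.$$
Exhaustion by annuli and the barrier $r^K$ give a solution $v'=O(r^K)$. It is unique in this class, by the barrier $r^{K-1}+r^{K+1}$. Interior estimates on balls of radius comparable to $\ell$ give
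$$|v'|+\ell|Dv'|+\ell^{7/4}[Dv']_{3/4,B_\ell(x)}\le C(1+L/\tau)\ell^K .$$
For $L=2C$ and large $\tau$, the map $v\mapsto v'$ sends $\mathcal V$ into a subset of $\mathcal V$ that is compact in $C^1_{\rm loc}$. It is continuous by uniqueness. The Schauder–Tychonoff theorem gives a fixed point $v$, which proves (A) and the height bound in (B).

For $x\in B_{R_2}\setminus\{0\}$, consider on $B_{2\ell}(x)$ the equation
$$\gamma_v^{ij}\partial_{ij}v=-\kappa\Phi-\mathcal M(h_*)-\mathcal R(v).$$
By (3.2), $\kappa\Phi$ is $O(\ell^{K-m-6})$ in $C^1$. The differences $\gamma_v-\gamma_0$ and $b_v-b_0$ are bounded in $C^{0,3/4}$ and are $O(\ell^{K-2})$ in $C^0$. Hence they are $O(\ell^{(K-2)/3})$ in $C^{0,1/2}$. Schauder's estimate gives $\|v\|_{C^{2,1/2}(B_\ell(x))}\le C\ell^3$, and (B) follows.

For (C), put $v=h-h_0$. It satisfies (3.3) with $h_0$ in place of $h_*$, and the two middle terms on the right now vanish to infinite order at $0$. Since every fiber meets the support, $v=O(r^K)$. As $v$ is $C^2$, we have $|v|+r|Dv|=O(r^k)$ for $k=2$.

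If this bound holds for some $k<2\tau$, the right side of (3.3) is $O(r^{k-1})$. Then (3.1), the maximum principle and the interior gradient estimate give the bound with $k+1$. Induction proves (C). ∎

## 4. Carleman estimate and unique continuation

Let $h$ be given by Theorem 3.4, and use the coordinates that flatten it. Put
$$\rho=(re^{-r})^\tau,\qquad w=r^{2-m}\rho^{-2}.$$

**Theorem 4.1.** *For large $\tau$, we have $|z|\le r^{-1/2}\rho(r)/\rho(R_5)$ on $\operatorname{spt}T$ over $B_{R_2}\setminus\{0\}$.*

*Proof of Proposition 3.3.* For $r\le R_6$ we have $r/R_5\le1-\tau^{-1/2}$, so
$$\rho(r)/\rho(R_5)\le(r/R_5)^{\tau/2}\le(5r)^{3K}e^{-\sqrt\tau/4}.$$
Thus $|z|\le\ell^{2K}$ over $B_{R_6}$. By (A) and (3.2), $|\mathcal M(h)|+|D\mathcal M(h)|\le C\ell^{2K-m-6}$ on $B_{R_7}$. Together with (B), this proves the proposition. ∎

### 4.1. Inner and outer variations

Where $t\le1/2$, the tangent plane of $T$ is spanned by vectors $\partial_i+P_i$ with $P_i\in\mathbb R^n$. Let
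$$\mu=(1-t^2/2)\,\|T\|\llcorner\{t\le1/2\},\qquad\mathcal T=t+|z|/\ell+\ell|\mathcal H| .$$
From now on $J$, $\mathsf A^{ij}=J\gamma^{ij}$ and $\langle\cdot,\cdot\rangle=N$ are evaluated at $(x,0)$. Their derivatives are $O(\theta)$, and $\mathsf A(0)=I$. Norms of vertical vectors refer to $N$. We write $|P|^2=\mathsf A^{ij}\langle P_i,P_j\rangle$ and $P_Y=Y^kP_k$.

**Lemma 4.2.** *Let $Y,V$ be vector fields and $\lambda$ a function, all in $C^1_c(B_{R_2}\setminus\{0\})$. Then*
$$\int\Big(\tfrac12|P|^2\operatorname{div}Y-\mathsf A^{ij}\langle P_j,P_k\rangle\partial_iY^k+J\langle\mathcal H,P_Y\rangle+O(\theta|Y||P|^2)\Big)d\mu=\mathrm{Err},\tag{4.1}$$
$$\int\Big(\lambda|P|^2+\mathsf A^{ij}\partial_j\lambda\,\langle z,P_i\rangle-\lambda J\langle\mathcal H,z\rangle+O(\theta|\lambda||z||P|)\Big)d\mu=\mathrm{Err},\tag{4.2}$$
$$\int\Big(2\langle z,P_V\rangle+|z|^2\operatorname{div}V+O(\theta|V||z|^2)\Big)d\mu=\mathrm{Err}.\tag{4.3}$$
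*The $O$-terms have dimensional constants. In each case $|\mathrm{Err}|\le C\int\Xi\,\mathcal T^3d\|T\|$, where $\Xi$ is respectively $|DY|+|Y|/\ell$, $\ |\lambda|+\ell|D\lambda|$, and $\ell|V|+\ell^2|DV|$.*

*Proof.* In all three computations, the set $\{t>1/2\}$ contributes only to Err. So does the replacement of coefficients at $(x,z)$ by their values at $(x,0)$.

Let $\Psi_s$ be the flow of $(Y,0)$. Stationarity and $\partial T=0$ give
$$\frac d{ds}\Big|_{s=0}\int e\big((\Psi_s)_*\vec T\big)\,d\|T\|=-T(\iota_Yd\omega).$$
On $\eta=\bigwedge_i(\partial_i+P_i)$, the function $e$ is smooth in $(G,P)$ and equals $\frac12J\gamma^{ij}N(P_i,P_j)+O(|P|^3)$. To first order, the flow multiplies $\eta$ by $1+s\operatorname{div}Y$ and replaces $P_i$ by $P_i-sP_k\partial_iY^k$. Differentiating $G$ contributes $O(\theta|Y||P|^2)$. Finally, $Y\equiv-P_Y$ modulo the plane of $\eta$, so (2.3) gives
$$\iota_Yd\omega(\eta)=JN(\mathcal H,P_Y)+O(\theta|Y||P|^2).$$
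This proves (4.1).

For (4.2), test stationarity with $\sum_c\phi_c\nabla z^c$, where $\phi=\lambda Nz$. We get
$$\int\sum_c\big(\nabla^Tz^c\cdot\nabla^T\phi_c+\phi_c\operatorname{tr}_T\nabla^2z^c\big)\,d\|T\|_G=0 .$$
Insert (2.2). On $\{t\le1/2\}$, use $\|T\|_G=(J+O(|P|))\mu$ and the fact that the inverse metric of the tangent plane is $\gamma^{ij}+O(|P|)$.

Identity (4.3) is the expansion of $T\big(d(|z|^2\,\iota_V(dx^1\wedge\dots\wedge dx^m))\big)=0$. ∎

### 4.2. Proof of Theorem 4.1

Let $\Lambda$ be the supremum of $|z|r^{1/2}/\rho$ on the support over $B_{R_2}\setminus\{0\}$. It is finite by (C). Suppose that $\Lambda>1/\rho(R_5)$; in particular $\Lambda\ge2^\tau$. Call a quantity *negligible* if it is $O(\tau^{-m}\Lambda^2)$.

*Step 1: local bounds.* Put $W(x)=\min\{\Lambda r^{-1/2}\rho,\ \ell^K\}$. Then $W\ge r^{2\tau}$, and $|z|\le CW$ on the support. The functions $\ell,\sigma,\rho,w,W$ vary by bounded factors on $B_{10\ell}(x)$.

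By (3.2), $|\Phi|\le CW$. Also $\ell^2\varpi(W)\le CW$, because $\log(1/W)\le2\tau\log(1/r)$. Thus (A) and (2.2) give $|\mathcal H|\le C\ell^{-2}W$ where $|z|\le CW$.

After dilating $B_{8\ell}(x)$ by $1/\ell$, Assumption 2.4 holds with height $CW/\ell$ and a fixed $\beta$. By (2.4) and the choice of $K$, for $0<|x|<R_3$,
$$\int_{\mathbf C_\ell(x)}\mathcal T^2d\|T\|\le C\ell^m(W/\ell)^2,\qquad\int_{\mathbf C_\ell(x)}\mathcal T^3d\|T\|\le C\ell^m\,\ell^{m+3}(W/\ell)^2.\tag{4.4}$$
Moreover
$$\int_{B_{R_3}}\tau w\,\ell^{m+3}(W/\ell)^2dx+\int_{B_{R_3}\setminus B_{R_5}}\tau w(W/\ell)^2dx\le C\tau^{-m}\Lambda^2.\tag{4.5}$$
Here we used $W\le\Lambda r^{-1/2}\rho$ in the first integral, and $W\le\ell^K$, $1/\rho<\Lambda$ in the second.

Let $\chi$ be a cutoff equal to $1$ on $B_{R_4}$ and supported in $B_{R_3}$, with $|D\chi|\le C/\ell$. All test fields below are multiplied by $\chi$ and have $\Xi\le C\tau w$. By (4.4), (4.5) and a covering of bounded overlap, every Err is negligible, and so is every term containing $D\chi$.

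By (C), near $0$ the bounds (4.4) also hold with $W=C'r^{2\tau}$. Hence all integrals converge at $0$, and the cutoff there required by Lemma 4.2 can be removed.

*Step 2: a positive quadratic form.* Define
$$\nu=\frac{\mathsf Ax\cdot x}{r^2},\quad Z=\frac{\mathsf Ax}{\nu},\quad k=\tau(1-r),\quad l=k+\frac r4,\quad\alpha=2k+m-2,\quad\psi=\alpha l+rl'.$$
Then $Z\cdot Dr=r$, $\ DZ=I+O(\theta r)$, and $rw'=-\alpha w$. Add (4.1) with $Y=\chi wZ$ to (4.2) with $\lambda=\chi wl$. The main terms in the integrand are $\chi w$ times
$$\frac r4|P|^2+\frac\nu{r^2}\Big(\alpha|P_Z-lz|^2+\psi\langle z,P_Z\rangle-\alpha l^2|z|^2\Big)+J\langle\mathcal H,P_Z-lz\rangle .$$
Identity (4.3) with $V=\frac12\chi w\psi r^{-2}\mathsf Ax$ replaces $\psi\langle z,P_Z\rangle$ by $(k\psi-\frac12r\psi')|z|^2$. A direct computation gives, for $r\le1/2$ and large $\tau$,
$$k\psi-\tfrac12r\psi'-\alpha l^2=rl\,(\tau-\alpha/4)+O(\tau r)\ge\tau^2r/5 .$$
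The $O(\theta)$-terms are bounded by $C\theta\chi w(r|P|^2+\tau^2r^{-1}|z|^2)$ with a dimensional constant, so they are absorbed. We obtain
$$\int\chi w\Big(\frac\tau{2r^2}|P_Z-lz|^2+\frac{\tau^2}{10r}|z|^2\Big)d\mu\le-\int\chi wJ\langle\mathcal H,P_Z-lz\rangle\,d\mu+C\tau^{-m}\Lambda^2.\tag{4.6}$$

*Step 3: the modulus of continuity.* By (2.2),
$$J\,|\mathcal H-\mathcal M(h)|\,|P_Z-lz|\le\frac\tau{2r^2}|P_Z-lz|^2+C\theta^2\frac{r^2}\tau\varpi(|z|)^2 .$$
Since $\varpi(|z|)\le(|z|+\rho)\log^{3/2}(e+1/\rho)$, the last term is at most
$$C\theta^2\tau^2r^2\log^3(1/r)\,(|z|^2+\rho^2)\le C\theta^2\tau^2r^{-1}(|z|^2+\rho^2).$$
This is where the exponent $3/2$ is decisive. The $|z|^2$ term is absorbed in (4.6). The $\rho^2$ term contributes $C\tau^2\int r^{1-m}d\mu\le C\tau^2$, which is negligible because $\Lambda\ge2^\tau$. By (A),
$$\frac{\tau^2}{20}\int\chi w\,r^{-1}|z|^2d\mu\le I+C\tau^{-m}\Lambda^2,\qquad I:=\int\chi w\kappa J\langle\Phi,P_Z-lz\rangle\,d\mu.\tag{4.7}$$

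*Step 4: the penalization has a good sign.* Let $\bar z=\bar y-h$, so that $\Phi=S\bar z$. Since $\partial T=0$, the function $\bar z$ is BV, with $|D\bar z|\le C\,\mathbf p_\sharp(t\|T\|)$. For $F\in C^1_c(B_{R_2})$,
$$\int F\cdot P_k\,d\mu=-Q\int\partial_kF\cdot\bar z\,dx,\qquad\int F\cdot z\,d\mu=Q\int F\cdot\bar z\,dx,$$
up to integrals of $C|F|$ and $|F||z|$, respectively, over $\{t>1/2\}$. Apply these identities to $I$. By (4.4) and (4.5), the errors are negligible.

Next we replace $\bar z$ by $\Phi$. The resulting error is at most
$$C\int_{B_{R_3}}\tau w\ell^{-1}\big(|D\Phi|+|\Phi|/\ell\big)|\bar z-\Phi|\,dx.\tag{4.8}$$
On a ball $B'=B_{\sigma(x')}(x')$, put $M'=\int_{\mathbf C_{3\sigma}(x')}t\,d\|T\|$. The definition of $S$, Poincaré's inequality and the mass bound give
$$\sup_{B'}|D\Phi|\le C\sigma^{-m}M',\qquad\int_{B'}|\bar z-\Phi|\le C\sigma M',\qquad M'^2\le C\sigma^m\int_{\mathbf C_{3\sigma}(x')}t^2d\|T\| .$$
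Summing over such balls and using (4.4),
$$\int_{B_\ell(x)}\big(|D\Phi|+|\Phi|/\ell\big)|\bar z-\Phi|\le C\sigma\ell^m(W/\ell)^2 .$$
As $\sigma/\ell=\ell^{m+3}$, (4.5) shows that (4.8) is negligible.

Finally, $\operatorname{div}(w\kappa JZ)=w\kappa J(-2k+O(\theta r))$. Up to negligible terms,
$$I=Q\int\chi w\kappa J\langle\Phi,Z\cdot D\Phi-l\Phi\rangle\,dx=Q\int\chi w\kappa J|\Phi|^2\big(k-l+O(\theta r)\big)\,dx\le0,$$
because $k-l=-r/4$. So the left side of (4.7) is negligible.

*Step 5: conclusion.* Choose $q$ in the support with $|z(q)|\ge\frac12\Lambda r^{-1/2}\rho$. By (B), it lies over $B_{R_5}$, and $W$ is comparable to $\Lambda r^{-1/2}\rho$ there. The rescaled form of (2.5), with a small fixed $s$, gives
$$\int_{\mathbf C_\ell(\mathbf pq)}|z|^2d\|T\|\ge c\,\ell^mW^2 .$$
By (4.4), the same bound holds for $\mu$, with a smaller $c$. The left side of (4.7) is therefore at least $c\tau^{2-m}\Lambda^2$. For large $\tau$ this contradicts Step 4. ∎

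## 5. Blow-up argument

The next proposition bounds the set of points of top density at doubling scales.

**Proposition 5.1.** *Fix a compact set, an exponent $s\in(m-2,m-1)$, and numbers $\eta,D,N_1>0$. There is $\varepsilon>0$ such that the following holds for $p\in\operatorname{spt}T$ in the compact set. If*
$$r\le\varepsilon,\qquad\Theta(p,2r)\le\Theta(p)+\varepsilon,\qquad r^{N_1}\le\mathbf d(p,r)\le D\,\mathbf d(p,r/16),$$
*then*
$$\mathcal H^s_\infty\big(\{q\in\mathbf B_{r/16}(p):\Theta(q)\ge\Theta(p)-\varepsilon\}\big)\le\eta r^s .$$

### 5.1. Proof of the main results

*Proof of Theorem 1.1.* By Theorem 3.1, it suffices to bound the dimension of the set of points that do not have infinite order. We work in a small compact ball on which $g$ is close to a constant metric.

Put $r_j=16^{-j}$. By monotonicity of $\mathbf d$, each such point $p$ satisfies, for some integer $N_0$,
$$\mathbf d(p,r_k)\ge r_k^{N_0}\quad\text{for infinitely many }k.\tag{5.1}$$
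Fix $N_0$, $s\in(m-2,m-1)$ and $\delta>0$. Apply Proposition 5.1 with $N_1=N_0/\delta$, $D=16^{N_1}$ and a small dimensional $\eta$.

By countable decomposition, it is enough to treat a set $A$ of points satisfying (5.1) with two further properties. Their densities lie in an interval of length $\varepsilon$. Moreover, for some $j_0\ge1$ with $r_{j_0}\le\varepsilon$, they satisfy $\Theta(p,2r)\le\Theta(p)+\varepsilon$ for all $r\le r_{j_0}$.

Call $j\ge j_0$ *good for $p$* if $r_j^{N_1}\le\mathbf d(p,r_j)\le D\,\mathbf d(p,r_{j+1})$. Let $k$ be as in (5.1). Among the indices $j<k$, the first inequality can fail only for $j<\delta k$, and the second fails at most $\delta k$ times. So at most $2\delta k$ of them are not good.

We build a tree of pairs $(F,j)$, with $F\subset A$ and $\operatorname{diam}F\le r_{j+2}$, starting from a finite partition of $A$ at $j=j_0$.

- If $j$ is good for some point of $F$, Proposition 5.1 partitions $F$ into countably many children $(F_i,j_i)$, with $j_i>j$ and $\sum r_{j_i}^s\le r_j^s$.
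- Otherwise call the node *bad*, and partition it into at most $C_1=C_1(m,n)$ children $(F_i,j+1)$.

Give $(F,j)$ the weight $r_j^sC_1^{-b}$, where $b$ counts its bad proper ancestors. The children of a node weigh no more in total than the node. Hence antichains have uniformly bounded total weight.

For $p\in A$ and $k$ as in (5.1), consider the first node containing $p$ with $j\ge k$. It has $b\le2\delta k$, so its weight is at least $r_j^{s+C_2\delta}$, where $C_2=2\log_{16}C_1$. Thus, for every $j_1$, the nodes with $j\ge j_1$ and weight at least $r_j^{s+C_2\delta}$ cover $A$. The maximal ones form an antichain, so $\mathcal H^{s+C_2\delta}(A)<\infty$. Let $\delta\downarrow0$ and $s\downarrow m-2$. ∎

*Proof of Theorem 1.2.* We use the regularity of harmonic coordinates under curvature bounds; compare [AKKLT, §2]. Write $\Sigma$ locally as a graph and mollify it. The induced metrics $g_k$ are uniformly Lipschitz, and their curvatures are uniformly bounded by the Gauss equation.

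On a small fixed ball, the $g_k$-harmonic functions with the coordinate functions as boundary values are $C^1$-close to those coordinates. They are bounded in $W^{2,q}$ for every $q<\infty$. In these new coordinates the metrics $\tilde g_k$ are bounded in $W^{1,q}$ and satisfy
$$\tilde g_k^{ij}\partial_{ij}\tilde g_k=-2\operatorname{Ric}(\tilde g_k)+O(|D\tilde g_k|^2).$$
Interior $L^q$ estimates give uniform $C^1$ bounds, so the right side is uniformly bounded.

Differentiating once gives a divergence form equation for $D\tilde g_k$, with Lipschitz coefficients and the divergence of a bounded field on the right. Campanato's estimate [Cam] bounds $D^2\tilde g_k$ locally in BMO. Hence $D\tilde g_k$ has a uniform modulus $C\varpi_1$. In the limit we obtain a $C^1$ chart of $\Sigma$ in which the metric is of class $\mathcal C_1$, and Theorem 1.1 applies. ∎

### 5.2. The final blow-up

*Proof of Proposition 5.1.* Suppose the statement fails for $p_k,r_k$ and $\varepsilon_k\to0$. We pass to subsequences freely, and assume $\Theta(p_k)\to\Theta_0$.

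The rescaled currents converge in $\mathbf B_2$ to a minimizer. Its density at $0$ is at least $\Theta_0$ and its mass ratio is at most $\Theta_0$, so it is a cone. If it is not planar, (F2) shows that the sets in the statement accumulate on a subspace of dimension at most $m-2$, which is a contradiction. So the limit is $Q[\![\pi_0]\!]$ with $Q=\Theta_0$.

Apply Lemma 2.3, take $r_k/16$ as the unit of length, and flatten the minimal graphs $h_k$. The resulting currents $T_k$ satisfy Assumption 2.4 with
$$W_k=64\,\mathbf d(p_k,r_k)/r_k\to0,\qquad\theta_k\to0,\qquad\beta_k=Cr_k\log^{3/2}(e+1/W_k)\to0 .$$
The last limit uses $W_k\ge r_k^{N_1}$.

Let $u_k,\mathcal K_k$ be given by (F4) with $E=CW_k^2$. We project the values of $u_k$ onto $\bar B_{W_k}$, which changes nothing over $\mathcal K_k$. Then $u_k/W_k\to u$ strongly in $L^2(B_3)$ and weakly in $W^{1,2}$.

*Step 1: $u$ is locally Dir-minimizing.* Put $U_k=\boldsymbol\xi\circ(u_k/W_k)$. Since $|B_3\setminus\mathcal K_k|\to0$, the fields $1_{\mathcal K_k}DU_k$ converge weakly to $D(\boldsymbol\xi\circ u)$. Hence, for $r<3$,
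$$\int_{B_r}|Du|^2\le\liminf2W_k^{-2}\mathbf e_k(B_r).\tag{5.2}$$
Let $v=u$ outside $B_r$, and let $\epsilon>0$. Choose $r<a_1<a_2<a_3<3$ so that the weak limit of $|DU_k|^2dx$ gives mass less than $\epsilon$ to $\bar B_{a_3}\setminus B_{a_1}$. Choose a Lipschitz map $v'$ such that $V'=\boldsymbol\xi\circ v'$ satisfies
$$\|V'-\boldsymbol\xi\circ v\|_{W^{1,2}}^2\le\epsilon(a_2-a_1)^2 .$$
Let $\chi$ pass from $0$ to $1$ across $B_{a_2}\setminus B_{a_1}$, and set
$$v_k=W_k\,\boldsymbol\xi^{-1}\boldsymbol\rho\big(V'+\chi(U_k-V')\big).$$
Then $v_k=u_k$ outside $B_{a_2}$ and $\operatorname{Lip}v_k\to0$. Also
$$\limsup W_k^{-2}\int_{B_{a_3}}|Dv_k|^2\le\int_{B_{a_1}}|Dv|^2+C_v\sqrt\epsilon .$$
Combining this with (2.7) and (5.2), and letting $\epsilon\to0$, we get $\int_{B_r}|Du|^2\le\int_{B_r}|Dv|^2$.

*Step 2: the sheets of $u$ do not all coincide.* Suppose $u=Q[\![\zeta]\!]$ on $B_{5/2}$, with $\zeta$ harmonic. Put $\hat h_k=h_k+W_k\zeta$. By (2.1) and $\beta_k\to0$, we have $\mathcal M(\hat h_k)=o(W_k)$ on $B_2$. By (F4),
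$$\int_{\mathbf C_2}|y-\hat h_k|^2d\|T_k\|=o(W_k^2).$$
Applying (2.5) relative to $\hat h_k$ gives $|y-\hat h_k|=o(W_k)$ on the support over $B_1$.

Lemma 2.1, with some $s_k=o(W_k)$ satisfying $s_k\ge W_k^2$, provides minimal graphs within $o(W_k)$ of $\hat h_k$. Thus $\mathbf d(p_k,r_k/16)=o(\mathbf d(p_k,r_k))$, contrary to the hypothesis. By (F3), the compact set
$$\Gamma=\{x\in\bar B_1:u(x)=Q[\![c]\!]\text{ for some }c\}$$
has $\mathcal H^s(\Gamma)=0$.

*Step 3: persistence of points of top density.* Fix $L$ and put $b=(s-m+2)/2$. Call $x\in B_1$ *$k$-controlled* if
$$\mathbf e_k(B_\varrho(x))\le LW_k^2\varrho^s\qquad\text{for all }\varrho\in[W_k,1].$$
By Vitali's lemma and (2.4), the other points are covered by disks of radii $\varrho_i\ge W_k$ with $\sum\varrho_i^s\le C/L$. The support over them therefore has $\mathcal H^s_\infty$ measure at most $C/L$.

Let $q_k=(x_k,z_k)$ have density at least $Q-o(1)$, with $x_k$ being $k$-controlled. Assume $x_k\to x_\infty$ and $z_k/W_k\to c$. We claim that $u(x_\infty)=Q[\![c]\!]$.

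Put $f_k(x)=\langle T_k,\mathbf p,x\rangle(|z-z_k|)$, and let $m_k(\varrho)$ be its mean on $B_\varrho(x_k)$. Since $\partial T_k=0$, we have $|Df_k|\le C\,\mathbf p_\sharp(t\|T_k\|)$.

Set $\varrho_k=W_k^{1+b/m}$. For $\varrho\in[\varrho_k,1]$, the controlled condition gives $\varrho^{-m}\mathbf e_k(B_\varrho(x_k))\le LW_k^b$. Poincaré's inequality then yields
$$|m_k(\varrho)-m_k(\varrho')|\le C\varrho\big(\varrho^{-m}\mathbf e_k(B_\varrho(x_k))\big)^{1/2}\qquad(\varrho/2\le\varrho'\le\varrho).$$
The right side is at most $C_LW_k\varrho^b$ for $\varrho\ge W_k$, and at most $C_L\varrho W_k^{b/2}$ for $\varrho\le W_k$.

The cylinder $\mathbf C_{\varrho_k}(x_k)$ has mass $(Q+o(1))\omega_m\varrho_k^m$. By monotonicity, all but $o(\varrho_k^m)$ of it lies within distance $\varrho_k$ of $q_k$. Hence $|m_k(\varrho_k)|\le C\varrho_k+o(W_k)=o(W_k)$. Summing over dyadic scales,
$$|m_k(\varrho)|\le C_LW_k\varrho^b+o(W_k)\qquad\text{for every fixed }\varrho .$$
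Now $f_k/W_k\to\sum_i|u_i-c|$ in $L^1$, and $u$ is continuous. This proves the claim.

Cover $\Gamma$ by finitely many open disks with $\sum\varrho_i^s\le1/L$. By the claim, for large $k$ these disks contain the projection of every point of density at least $\Theta(p_k)-\varepsilon_k$ that lies over a $k$-controlled point. Since $W_k\to0$, the rescaled sets in the statement have $\mathcal H^s_\infty$ measure at most $C/L$ for large $k$. As $L$ is arbitrary, this is a contradiction. ∎

## 6. Optimality of the regularity assumption

We prove Theorem 1.3; the notation in this section is independent of the preceding ones. It suffices to treat $(m,n)=(2,4)$ in case (1) and the curve case $(m,n)=(1,1)$ in case (2). Products with Euclidean factors preserve the calibrations below and give the other dimensions.

Let $F\subset\mathbb R$ be closed, periodic, nowhere dense, $\epsilon$-dense and of positive measure. Let $d=d(x^1)$ be a regularized distance from $F$ [St, Chapter VI]. Thus $d$ is comparable to $\operatorname{dist}(\cdot,F)$, and $|d^{(j)}|\le C_jd^{1-j}$. Fix $M\ge8$, take $\epsilon$ small, and put
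$$E=\exp(-d^{-M}),\qquad k=d^{-M-1},$$
with $E=0$ on $F$.

For a function of $x$ and a vertical variable $w$, write $\phi=O^*(A)$ if $|\partial_x^i\partial_w^j\phi|\le C_{ij}Ak^iE^{-j}$ for $x^1\notin F$ and all $i,j$.

**Lemma 6.1.** *If $c>0$, $\phi=O^*(d^{-c}E^2)$, and $\phi=0$ for $x^1\in F$, then $\phi$ is of class $\mathcal C_{c/M}$. Its $C^1$ norm tends to $0$ with $\epsilon$.*

*Proof.* We have $kE\le1$, $\operatorname{Lip}E\le1$ and $d^{-c}=\log^{c/M}(1/E)$. So $\phi$ is $C^1$, with $|D\phi|\le CE\log^{c/M}(1/E)$, and $|D^2\phi|\le C\log^{c/M}(1/E)$ where $E>0$.

Take two points at a small distance $s$. If $E\le2s$ at one of them, use the first bound at both. Otherwise $E\ge s$ on the segment joining them, and the second bound applies. ∎

In both examples, $T$ is the sum of the graphs of $u$ and $-u$, where $u$ is smooth and vanishes exactly when $x^1\in F$. At such a point both graphs are horizontal, while arbitrarily close fibers contain two points of the support. So all these points are singular, and they have positive $\mathcal H^m$ measure. It remains to calibrate $T$ by the differential of a $C^1$ form.

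### 6.1. The exponent $3/2$

Use coordinates $\zeta=x^1+ix^2$ and $w\in\mathbb C^2$, with $|w|<1$. Put $\delta=d^{M/2}$ and $\phi=-d^{-M}$.

*The sheets.* On each component of $\mathbb R\setminus F$, let $s$ be a primitive of $\delta k=d^{-1-M/2}$, and put $t_j=s^{-1}(j)$ for $j\in\mathbb Z$. Choose $\chi\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. With $e_0,e_1$ the standard basis of $\mathbb C^2$, define
$$u=\sum_j\chi(s(x^1)-j)\,\exp\big(\phi(t_j)+\phi'(t_j)(\zeta-t_j)\big)\,e_{j\bmod2}.$$
The $j$th term is supported where $|x^1-t_j|\le Cd^{1+M/2}$. Since $|\phi''|\le Cd^{-M-2}$, its exponential factor has modulus comparable to $E$ there. At most two terms are nonzero at any point, and they are orthogonal. The exponentials are holomorphic, so
$$|u|\simeq E,\qquad u=O^*(E),\qquad\bar\partial u=O^*(\delta kE).$$

*An algebraic identity.* Let $\omega_0(v,v')=\langle iv,v'\rangle$, using the real inner product. For vectors $e=(Z,v)$ and $e'=(Z',v')$, put $Z^\pm=(Z\mp iZ')/2$ and $v^\pm=(v\mp iv')/2$.

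A real $2$-form $\Omega$ with vertical part $(1-\delta)\omega_0$ has a horizontal part $c\,dx^1\wedge dx^2$. Its mixed part is $\omega_0(v,\mathbf aZ')+\omega_0(\mathbf aZ,v')$ for a unique real linear map $\mathbf aZ=\alpha Z-\beta\bar Z$, with $\alpha,\beta\in\mathbb C^2$. Thus
$$\Omega(e,e')=c(|Z^+|^2-|Z^-|^2)+(1-\delta)(|v^+|^2-|v^-|^2)+2\langle A^+,v^+\rangle+2\langle A^-,v^-\rangle,$$
where $A^+=\alpha Z^+-\beta\overline{Z^-}$ and $A^-=\beta\overline{Z^+}-\alpha Z^-$. Associate to $\Omega$ the tensor
$$g=\varrho|d\zeta|^2-\operatorname{Re}(\mu\,d\zeta^2)+|dw|^2,\qquad\varrho=c+\frac{|\alpha|^2}\delta+\frac{|\beta|^2}{2-\delta},\qquad\mu=\frac{2\,\alpha\cdot\bar\beta}{\delta(2-\delta)}.$$
Completing squares gives
$$\frac{|e|_g^2+|e'|_g^2}2-\Omega(e,e')=\delta\Big|v^+-\frac{A^+}\delta\Big|^2+(2-\delta)\Big|v^--\frac{A^-}{2-\delta}\Big|^2+\Big(\varrho+c-\frac{|\beta|^2}\delta-\frac{|\alpha|^2}{2-\delta}\Big)|Z^-|^2 .$$
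Suppose that $c-1$, $|\alpha|^2/\delta$ and $|\beta|^2/\delta$ are small. Then $g$ is a metric and $\Omega$ has comass at most $1$. Taking $Z=1$ and $Z'=i$ shows that $\Omega$ calibrates the graph of $\pm u$ provided that, along this graph,
$$\alpha=\pm\delta\,\partial u,\qquad\beta=\pm(2-\delta)\,\bar\partial u.\tag{6.1}$$

*The calibration.* Start from the closed form
$$\Omega_0=dx^1\wedge dx^2+d\big(\tfrac12(1-\delta)\langle iw,dw\rangle\big).$$
Its coefficients $\alpha_0,\beta_0$ are $\delta'$ times linear functions of $w$. Since $M\ge8$, the function $\delta'^2/\delta$ is small and extends by zero to a $C^{1,1}$ function. So the associated metric $g_0$ is $C^{1,1}$.

Let $\mathbf a^\pm(x)$ be the map required by (6.1), minus the map $\mathbf a$ of $\Omega_0$ at $(x,\pm u)$. Then $\mathbf a^\pm=O^*(\delta kE)$. Take a smooth $\eta$ equal to $1$ near $0$ and vanishing on $[1/4,\infty)$, and set
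$$\Omega=\Omega_0+dP,\qquad P=\sum_\pm\eta\Big(\frac{|w\mp u|^2}{|u|^2}\Big)\,\omega_0(w\mp u,\mathbf a^\pm d\zeta).$$
The $1$-form $P$ is horizontal, is $O^*(\delta kE^2)$, and is supported in $|w|\le2|u|$. It extends by zero to a $C^1$ form. By construction, (6.1) holds on both graphs.

On $\{|w|\le2|u|\}$, the coefficients $\alpha,\beta,\alpha_0,\beta_0$ are $O^*(\delta kE)$, and $c-1=O^*(\delta k^2E^2)$. The smallness conditions therefore hold, and
$$g-g_0=O^*(\delta k^2E^2)=O^*(d^{-3M/2-2}E^2).$$
By Lemma 6.1, $g$ is of class $\mathcal C_{3/2+2/M}$. Where $x^1\in F$, the metric is Euclidean and $\Omega$ is the Kähler form, which calibrates the horizontal plane. So $T$ is calibrated everywhere. Taking $M$ large proves (1).

### 6.2. Codimension one and embedded examples

Now $x,w\in(-1,1)$ and $u=E$. Choose $\eta\in C_c^\infty((\frac12,\frac32))$ with $\eta(1)=0$ and $\eta'(1)=1$. Define
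$$\phi(x,w)=\int_0^x\sqrt{1+E'^2}+\frac{EE'}{\sqrt{1+E'^2}}\,\eta(|w|/E),\qquad\varrho=\frac{\phi_x}{\sqrt{1-\phi_w^2}},$$
where the second term of $\phi$ is zero for $x\in F$.

Then $\phi\in C^1$, $\ \phi_w=O^*(kE)$, and $\varrho-1=O^*(k^2E^2)$. By Lemma 6.1, the metric $g=\varrho^2dx^2+dw^2$ is of class $\mathcal C_{2+2/M}$. By construction, $|d\phi|_g=1$.

On the curves $w=\pm E$ we have $(\phi_x,\phi_w)=(1,\pm E')/\sqrt{1+E'^2}$, and hence $\varrho=1$. So $d\phi$ calibrates both curves.

Finally, $(x,w)\mapsto(\varrho\cos x,\varrho\sin x,w)$ parametrizes an embedded surface of class $\mathcal C_{2+2/M}$ in $\mathbb R^3$. Its metric is $g+d\varrho^2\ge g$, with equality on vectors tangent to the two curves, because $\varrho\equiv1$ along them. Thus $d\phi$ also calibrates $T$ in this surface. Taking $M$ large proves (2). ∎

## References

[Alm] F. J. Almgren, Jr., *Almgren's big regularity paper*, World Scientific, 2000.

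[AKKLT] M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, *Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem*, Invent. Math. 158 (2004).

[BD] C. Brena, S. Decio, *Unique continuation for area minimizing currents*, arXiv:2406.07600.

[BDF] C. Brena, C. De Lellis, F. Franceschini, *$C^\infty$ rectifiability of stationary varifolds*, arXiv:2503.00649.

[Cam] S. Campanato, *Equazioni ellittiche del II ordine e spazi $\mathcal L^{(2,\lambda)}$*, Ann. Mat. Pura Appl. 69 (1965).

[DMS] C. De Lellis, P. Minter, A. Skorobogatova, *The fine structure of the singular set of area-minimizing integral currents III*, preprint, 2023.

[DS1] C. De Lellis, E. Spadaro, *$Q$-valued functions revisited*, Mem. Amer. Math. Soc. 211 (2011).

[DS2] C. De Lellis, E. Spadaro, *Multiple valued functions and integral currents*, Ann. Sc. Norm. Super. Pisa 14 (2015).

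[DS3] C. De Lellis, E. Spadaro, *Regularity of area minimizing currents I: gradient $L^p$ estimates*, Geom. Funct. Anal. 24 (2014); arXiv:1306.1195.

[DS4] C. De Lellis, E. Spadaro, *Regularity of area minimizing currents II: center manifold*, Ann. of Math. 183 (2016).

[DS5] C. De Lellis, E. Spadaro, *Regularity of area minimizing currents III: blow-up*, Ann. of Math. 183 (2016).

[GS] M. Goering, A. Skorobogatova, *Flat interior singularities for area almost-minimizing currents*, arXiv:2309.09634.

[GT] D. Gilbarg, N. Trudinger, *Elliptic partial differential equations of second order*, Springer, 2001.

[Har] P. Hartman, *On the local uniqueness of geodesics*, Amer. J. Math. 72 (1950).

[Hör] L. Hörmander, *Uniqueness theorems for second order elliptic differential equations*, Comm. Partial Differential Equations 8 (1983).

[HS] A. Halavati, L. Spolaor, *Carleman estimates for stationary $Q$-valued maps: a variational approach*, arXiv:2508.14388.

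[KW] B. Krummel, N. Wickramasekera, *Analysis of singularities of area-minimizing currents, Part IV*, arXiv:2611.40208.

[Liu] Z. Liu, *On a conjecture of Almgren II: area-minimizing submanifolds with fractal singular sets on almost any manifold*, arXiv:2512.24859.

[Mes] V. Z. Meshkov, *On the possible rate of decay at infinity of solutions of second order partial differential equations*, Math. USSR-Sb. 72 (1992).

[NR] S. Nardulli, R. Resende, *Interior regularity of area minimizing currents within a $C^{2,\alpha}$-submanifold*, arXiv:2404.17407.

[OAI] OpenAI, *A codimension-one bound for the singular set of a stationary integral varifold*, preprint, 2026, github.com/openai/math.

[Sim] L. Simon, *Lectures on geometric measure theory*, Australian National University, 1983.

[St] E. M. Stein, *Singular integrals and differentiability properties of functions*, Princeton University Press, 1970.
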